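# Polynomial growth of Sobolev norms for the defocusing cubic NLS on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the defocusing cubic Schrödinger equation on the square torus with $\|u(t)\|_{H^s}\asymp t^{s-1}$ as $t\to\infty$, for all $s$ in an interval $(1,s_0]$. This disproves, for these $s$, Bourgain's conjecture that Sobolev norms grow more slowly than every power of time.

## 1. Introduction

Defocusing Schrödinger equations on tori are globally well posed up to the energy-critical power; for three dimensions see [1, 11, 17]. The central remaining question is whether, and how fast, the global solutions can send energy to high frequencies. Bourgain [3] posed it for
$$i\partial_tu+\Delta u=|u|^2u,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2,\tag{1.1}$$
and conjectured that $\|u(t)\|_{H^s}=O(t^\epsilon)$ for every $\epsilon>0$ [3, (5.10)].

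Polynomial upper bounds are due to Bourgain [2] and Staffilani [16]. For integer $s$ one has $O(t^{s-1+\epsilon})$ [15]. Arbitrarily large finite growth was proved in [5] and quantified in [8]. Unbounded orbits were found for modified nonlinearities [9] and on $\mathbb R\times\mathbb T^2$ [10]. Recently Chen [4] constructed unbounded orbits of (1.1) in every $H^s$, $s>1$. For $s>2$ he obtained the rate $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$, which is consistent with the conjecture.

**Theorem.** *Let $s_0=1+5\cdot10^{-5}$. There is $u_0\in H^{s_0}(\mathbb T^2)$ whose solution of (1.1) satisfies*
$$c(1+t)^{s-1}\le\|u(t)\|_{H^s}\le C(1+t)^{s-1}\qquad(t\ge0,\ 1<s\le s_0).$$

By scaling, the same holds for the cubic equation on every rectangular torus with two commensurable periods. This includes the energy-critical equation in dimension four. We have not optimized $s_0$. The proof does not cover smooth data or other powers.

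**Method.** We take two ideas from [4]. A harmonic of a one-dimensional solution can drive three-wave interactions, and one-dimensional modes can absorb transverse waves. The new ingredients are these.

* Bounded offsets of the frequencies isolate one infinite resonant chain. Its dynamics is a dyadic shell model of the kind studied in [6, 13], and it carries a fixed amount of energy to frequency $t$ at time $t$.
* Small auxiliary waves erase what the cascade leaves behind, before detuning takes effect.
* The remaining error obeys a backward energy estimate with a $2$-adic weight.

**Parameters.** From now on
$$\delta=10^{-3},\qquad\kappa=\delta/10,\qquad s=s_0=1+\kappa/2,\qquad\gamma=\kappa/8.$$
We choose small $\varepsilon_0,\varepsilon,\rho$ and a large integer $j_0$, in this order, and put
$$g=\rho^3,\qquad N_j=2^{j/2},\qquad\mu_j=N_j^{-1-\kappa},\qquad t_0=N_{j_0}.$$
Implicit constants never depend on $j_0$ or on the final time $T$ below. When a bound displays a power of $\varepsilon_0$, $\varepsilon$ or $\rho$, its constant depends only on earlier choices. The symbol $o(1)$ refers to $j_0\to\infty$.

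## 2. Axial solutions and dressed waves

Divide all frequencies in $\mathbb Z[i]$ by $2-i$ and rescale the equation. The frequency lattice becomes
$$\Gamma=\tfrac{2+i}5\mathbb Z[i]=\{n=(\xi,\eta)\in(\tfrac15\mathbb Z)^2:\ \xi-2\eta\in\mathbb Z\}.$$
On $\Gamma$ we have $\xi\in\mathbb Z$ if and only if $\eta\in\mathbb Z$. The frequencies $k=(k,0)$, $k\in\mathbb Z$, are *axial*, and the others are *transverse*. We identify functions with their Fourier coefficients.

After a phase rotation depending on the mass, the equation is
$$(i\partial_t+\Delta)u=\mathcal N(u):=\mathcal N(u,u,u),\qquad\mathcal N(f_1,f_2,f_3)=f_1\bar f_2f_3-\langle f_1,f_2\rangle f_3-\langle f_3,f_2\rangle f_1.\tag{2.1}$$
Write $E_n=e^{i(n\cdot x-|n|^2t)}$ and $u=\sum\tilde u_nE_n$.

A *triad* is a relation $n_1+n_2=n_3+k$ with $k$ axial. Its *label* is $(k,m)$, where $m=(n_1-k)\cdot(n_2-k)\in\frac15\mathbb Z$. If its four frequencies are distinct, it contributes
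$$2\overline{\tilde u_k}\,e^{2imt}\tilde u_{n_1}\tilde u_{n_2}\ \text{ to }\ i\partial_t\tilde u_{n_3},\qquad2\tilde u_ke^{-2imt}\tilde u_{n_3}\overline{\tilde u_{n_2}}\ \text{ to }\ i\partial_t\tilde u_{n_1}.\tag{2.2}$$
A triad is *trivial* if $k\in\{n_1,n_2\}$. Trivial triads containing a transverse frequency do not occur in $\mathcal N$.

We use the following facts about small axial solutions. They are collected in this normalization in [4, §2.1].

* **(B1)** [7] The Birkhoff map $\Phi$ is a real analytic symplectic diffeomorphism of $L^2$ and of $H^1$, with $\Phi(0)=0$ and $d\Phi(0)=\mathrm{Id}$. It commutes with translations and phase rotations. It conjugates (2.1) to $i\dot\zeta_p=(p^2+\chi_p(I))\zeta_p$, where $I_p=|\zeta_p|^2$. Put $\Psi=\Phi^{-1}$.
* **(B2)** [12] The maps $\Phi-\mathrm{Id}$ and $\Psi-\mathrm{Id}$ are analytic from $H^1$ to $H^2$.
* **(B3)** [14, Theorem 18.1 and Corollary 18.2; see also the appendix of 4] The map $\chi$ is analytic from a neighborhood of $0$ in $\ell^2$ to $\ell^2$, with $\chi(0)=0$ and $d\chi(0)=-\mathrm{Id}$.

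Put $\mathcal S(V)G=i(d\Phi(V)-\mathrm{Id})(-iG)$. Since $\Phi$ is symplectic, the transpose of $d\Phi$ is conjugate to $d\Psi$. Duality and interpolation give, for $V$ small in $H^1$,
$$\mathcal S(V):H^a\to H^{a+1},\qquad-2\le a\le1.\tag{2.3}$$

In the next lemma $|f|_1$ and $|f|_2$ are the $\ell^1$ and $\ell^2$ norms of $(1+|k|/N)^sf_k$.

**Lemma 1.** *Let $U(t)=D+U'$ be axial, with $\sum\langle k\rangle^s|D_k|+\|U'\|_{H^2}\lesssim1$. Suppose that $Q=(i\partial_t+\Delta)U$ is bounded in $H^1$. Let $n\in\Gamma$ satisfy $\xi\notin\mathbb Z$ and $|\xi|\asymp|n|=N$. There are axial functions $f_1,f_2$ with $|f_i|_1\lesssim N^{-1}$ such that, for $a\in\mathbb C$, the function $\psi=\mathcal D_na:=aE_n(1+f_1)+\overline{aE_n}f_2$ satisfies*
$$(i\partial_t+\Delta)\psi-2(|U|^2-\|U\|_2^2)\psi-U^2\bar\psi=-2UD_{>N/4}\overline{aE_n}+aE_nf_3+\overline{aE_n}f_4,$$
*where $|f_3|_2+|f_4|_2\lesssim N^{-3/2}+N^{-1}\|Q-\mathcal N(U)\|_2$.*

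*Proof.* Let $x$ be the axial variable. Define
$$\mathsf T(f,h)=\sum_{k\ne k'}\frac{f_k\bar h_{k'}e^{i(k-k')x}}{(k-k')(\xi-k')},\qquad\Theta=-\mathsf T(U,U),\qquad\Theta'=-\!\!\sum_{|k|,|k'|\le N/4}\frac{U_kU_{k'}e^{i(k+k')x}}{2(n-k)\cdot(n-k')}.$$
Then $|\Theta|_1+|\Theta_x|_1\lesssim N^{-1}$, $|\Theta'|_1\lesssim N^{-2}$, and
$$(i\partial_t+\partial_x^2+2i\xi\partial_x)\Theta=2(|U|^2-\|U\|_2^2)+\mathsf T(U,Q)-\mathsf T(Q,U).$$
For $|k-k'|>N$ the weighted kernel of $\mathsf T$ is $O(N^{-2}(|k|+|k'|))$. For $|k-k'|\le N$ the kernel is
$$\frac1{\xi(k-k')}+O\Big(\frac{\langle k\rangle}{N|\xi-k'|}\Big),$$
and $\sum|h_{k'}|/|\xi-k'|\lesssim N^{-1}\|h\|_{H^1}$. The leading part of the kernel sees only $U\bar Q-Q\bar U$, which vanishes when $Q=\mathcal N(U)$. Hence
$$|\mathsf T(U,Q)-\mathsf T(Q,U)|_2\lesssim N^{-2}+N^{-1}\|Q-\mathcal N(U)\|_2.$$

Take $\psi=aE_ne^\Theta+\overline{aE_n}\,\Theta'(1+\overline{\Theta_{\le N}})$. The quantities $\partial_t\Theta_{\le N}$, $\xi\partial_x\Theta_{\le N}$ and $\partial_x^2\Theta_{\le N}$ are $O(1)$, while $\Theta_x^2$ and $e^\Theta-1-\Theta_{\le N}$ are $O(N^{-2})$. Up to admissible errors, the left side in the lemma is therefore $-(U^2-U_{\le N/4}^2)\overline{aE_n}$. Finally, $U^2-U_{\le N/4}^2=2UD_{>N/4}+O(N^{-3/2})$ in $|\cdot|_1$. ∎

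**Lemma 2.** *If $\sum\langle p\rangle^s|\zeta_p|$ is small, then $|\chi_n(I)|\lesssim\langle n\rangle^{-3/2}$.*

*Proof.* Let $U=\Psi(\zeta(t))$ be the exact solution, let $D=\zeta$, and let $N=|n|$ be large. Vary $\zeta_n$ in a unit direction that preserves $I$ to first order. By (B2) and duality this gives a solution $v=cE_ne^{-i\chi_nt}+O_{L^2}(N^{-1})$ of the linearized equation, with $|c|=1$.

Construct $\psi$ as in Lemma 1, omitting $k'=n$ from $\mathsf T$. This omission and the variation of the mass add $O(N^{-1})U+O_{L^2}(N^{-2})$ to the residual, with a scalar first factor. Note that $\langle U,v\rangle=O(N^{-1})$. The linearized flow is symplectic, so $\frac d{dt}\operatorname{Im}\langle\psi,v\rangle$ is $O(N^{-3/2})$ plus the pairing of $2UD_{>N/4}\overline{aE_n}$ with $cE_ne^{-i\chi_nt}$.

This pairing involves $U_kD_{2n-k}$. The terms with $|k|>N/2$ sum to $O(N^{-2})$. The others oscillate with frequency $\gtrsim N^2$, and we integrate them by parts. Thus $\operatorname{Im}(a\bar ce^{i\chi_nt})$ changes by $O(N^{-1}+tN^{-3/2})$ on $[0,t]$. If $\chi_n\ne0$, take $a=ic$ and $t=\pi/|\chi_n|$. ∎

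## 3. The network

A network mode has frequency $v+o$, with *position* $v\in\Gamma$ and axial *offset* $o\in\mathbb Z$. Suppose that $v_1\perp v_2$ and $v_3=v_1+v_2$. Write $\xi(v_1):\xi(v_2)=x_1:x_2$ with coprime integers $x_1,x_2$. If
$$o_1=o_3+x_2\theta,\qquad o_2=o_3-x_1\theta,\tag{3.1}$$
then the three modes form a triad with
$$k=o_1+o_2-o_3,\qquad o_1-k=x_1\theta,\qquad o_2-k=-x_2\theta,\qquad m=-x_1x_2\theta^2.$$
Its label does not change when the positions are dilated.

Let $L$ be $6$ times a product of primes larger than $5$, to be chosen below. The *nodes* of level $j\ge j_0$ have positions
$$v_{j,r}=\tfrac L5(2+i)(1+i)^ji^r,\qquad r\in\mathbb Z/4.$$
They lie on the lines spanned by $(2,1),(1,-2),(1,3),(3,-1)$. We give them the offsets $3\beta,-12\beta,18\beta,-2\beta$, respectively. The *chain triads* $v_{j,r}+v_{j,r+1}=v_{j+1,r}$ then satisfy (3.1):

| shape | $k/\beta$ | $m/\beta^2$ |
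|---|---|---|
| $(2,1)+(-1,2)=(1,3)$ | $-27$ | $450$ |
| $(2,1)+(1,-2)=(3,-1)$ | $-7$ | $-50$ |
| $(1,3)+(-3,1)=(-2,4)$ | $28$ | $300$ |
| $(1,3)+(3,-1)=(4,2)$ | $13$ | $-75$ |

Let $M=M(\varepsilon_0)$ be the integer fixed in Section 5. For each $\nu\le M$ we attach six modes to the node $(j,r)$.

* Two *helpers* $p,q$ have positions $v_{j-1,r},v_{j-1,r+1}$. They form a *feeding triad* with the node.
* A helper at position $(\xi,\eta)$ has a *partner* at $(\eta^2/\xi,-\eta)$ and an axial *damper* at the sum of these positions. These three form a *damping triad*.

The *type* of a mode or triad records its role, the index $\nu$, and the line of its node. We define the new offsets by (3.1), with an independent parameter $\theta$ for each type of feeding or damping triad.

Chain, feeding and damping triads are called *designed*. Let $S_1$ be the finite set of their labels. A mode $\alpha$ attached to level $j$ has frequency $n_\alpha$ and *size* $N_\alpha=N_j$, and we put $\mu_\alpha=\mu_j$. We have $|\xi_\alpha|\asymp|n_\alpha|\asymp N_\alpha$. Transverse network modes have $\xi_\alpha,\eta_\alpha\notin\mathbb Z$.

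From now on all frequencies lie in the sublattice $5\eta/L\in2^{\lfloor(j_0-1)/2\rfloor}\mathbb Z$. Let $P(\eta)$ be the largest power of $2$ dividing $5\eta/L$, with $P(0)=\infty$. For transverse network modes, $P(\eta_\alpha)\asymp N_\alpha$.

**Lemma 3.** *There are offsets, an integer $L$, and a finite set $S$ with $S_1\subset S\subset\mathbb Z\times(\mathbb Z\setminus0)$, such that the following hold for large $j_0$. Distinct types have distinct offsets or labels, and:*

*(a) Suppose a triad has label in $S_1$, its output $n_3$ is a network mode of size $N$, and $P(\eta_1),P(\eta_2)\ge N^{3/4}$. Then it is designed, or it is a chain triad from level $j_0-1$ to level $j_0$.*

*(b) Suppose a nontrivial triad has two network modes among $n_1,n_2,n_3$, with sizes in $[N,N^{1.1}]$, and $|k|\lesssim N^{1/10}$. Then either $|m|\gtrsim N$, or its label is in $S$ and its third frequency has $|\xi|,P(\eta)\gtrsim N$. If its label is in $S_1$, it is designed.*

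*(c) To each $(k,m)\in S$ one can assign three "words" $(a,b,c)=(k+d,\,k+d+d',\,k+d')\in\mathbb Z^3$ with $dd'=m$, so that all letters of all words are distinct.*

*Proof.* The offsets are distinct linear forms in $\beta$ and the $\theta$'s. For $(k,m)\in S_1$ and offsets $o,o'$, consider the polynomials
$$\mathsf D=(o-k)^2-4m,\qquad(o-k)(o'-k)-m,$$
together with the differences of offsets and of labels. By Hilbert's irreducibility theorem we can choose integer parameters so that the nonzero polynomials take nonzero values, and those $\mathsf D$ that are not squares of polynomials take nonsquare values. For each nonsquare value of $\mathsf D$, include in $L$ a prime larger than $5$ modulo which it is a nonresidue.

For a feeding or damping triad, $o-k$ is proportional to its parameter $\theta$ only for its three member types. For a chain triad this happens only for the four node types.

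(a) Let $n_3$ have position $(\xi,\eta)$ and offset $o$. Put $b=o-k$ and $x=\xi_1-\xi_2$. The triad equation says
$$x^2=\mathsf D+2b\xi+\xi^2+4\eta_1\eta_2.$$
Since $\eta_1+\eta_2=\eta$, it implies $|x|\lesssim N$. Reduction modulo the primes in $L$ shows that $\mathsf D$ is a square.

If $b$ is not proportional to $\theta$, then $\mathsf D$ is a quadratic form of rank two, and hence not a square. For the node type not belonging to a chain triad, the table gives $\mathsf D/\beta^2=-1175,\,825,\,-575,\,925$, none of which is a square. For an input type, say the first, $\mathsf D=b^2(1+4x_2/x_1)$ with
$$x_2/x_1\in\{\pm2,\pm3,4,9\}^{\pm1}.$$
This is a square only if $x_2/x_1=2$, and then $\eta^2=4\xi^2$. The only other possibility is that $n_3$ has the output type, for which $\mathsf D=(x_1+x_2)^2\theta^2\ne0$.

In these two cases put $x_0=\sqrt{\mathsf D}+b\xi/\sqrt{\mathsf D}$. Then
$$(x-x_0)(x+x_0)=\xi^2(1-b^2/\mathsf D)+4\eta_1\eta_2.$$
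The right side is divisible by a power of $2$ that is $\gtrsim N^{3/2}$. The factors on the left have bounded denominators and size $O(N)$, and their difference has bounded $2$-adic valuation. So one of them vanishes, and
$$x=\pm x_0,\qquad(\eta_1-\eta_2)^2=\eta^2+\xi^2(1-b^2/\mathsf D).$$
In the input case the last expression is $44\xi^2/9$, which is not a square. In the output case the sets $\{\xi_1,\xi_2\}$ and $\{\eta_1,\eta_2\}$ are determined, so they are those of the designed triad. The opposite matching is not in $\Gamma$, because $\eta_1-\eta_2\notin\mathbb Z$.

(b) Define the position and offset of the third frequency by $v_1+v_2=v_3$ and $o_1+o_2=o_3+k$. Then
$$m=v_1\cdot v_2+\big[\xi(v_1)(o_2-k)+\xi(v_2)(o_1-k)\big]+(o_1-k)(o_2-k).$$
The first term is zero or $\gtrsim N^2$ in modulus. The bracket is $O(N^{1.2})$, and is zero or $\gtrsim N$ in modulus. The last term is $O(N^{1/5})$. Hence $|m|\gtrsim N$ unless the first two terms vanish, which we now assume.

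Suppose $n_1,n_2$ are network modes. Their positions are orthogonal, so $o_1\ne o_2$. Put $\lambda=\xi(v_1)/\xi(v_2)$. Then $\lambda\ne-1$, $m\ne0$, and
$$k=o_2+\frac{o_1-o_2}{1+\lambda}.$$
The ratio $\lambda$ ranges over finitely many sequences $\lambda_02^l$, $l\in\mathbb Z$. Only finitely many of these values give $k\in\mathbb Z[1/2]$.

Suppose instead that $n_1,n_3$ are network modes. The equation $v_1\cdot(v_3-v_1)=0$ fixes their ratio. Equal types would give a trivial triad, so $o_2-k=o_3-o_1\ne0$. It follows that $\xi(v_2)\ne0$ and $m\ne0$, and that $k$ is determined.

Let $S$ consist of all labels so obtained with $k\in\mathbb Z[1/2]$. Multiply all offsets by $2^h$, with $h$ large. This multiplies $k$ by $2^h$ and $m$ by $4^h$, makes $S$ integral, and preserves everything above.

Now let the label be in $S_1$. If $n_3$ is a network mode, apply (a). If $n_1,n_2$ are network modes, then $(o_1-k)(o_2-k)=m$ holds identically in the parameters, so both factors are proportional to $\theta$. Orthogonality and the table leave only the two input types. The vanishing of the bracket fixes their ratio.

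(c) Take $d=2^i$ with distinct exponents $i$, chosen independently of $h$ so that the numbers $m/d$ are distinct. The letters $a$ are $O(2^h)$ and have distinct $2$-adic valuations. The letters $b,c$ differ by $d$ and equal $m/d+O(2^h)$. For large $h$ all letters are distinct. ∎

## 4. The background

Give the chain triads the coupling $\mathsf c=1$ and the other designed triads the coupling $\mathsf c=\varepsilon$. For a damper with indices $j,\nu$, put $A^\infty=\nu\mu_j/\varepsilon$.

**Lemma 4.** *There is an axial solution $V^\infty$ whose initial Birkhoff coordinates $b^\infty$ are $O(\rho)$ at the letters, equal $A^\infty/g+O(|p|^{-5/2})$ at each damper $p$, and vanish elsewhere. The time means $R(k,m)$ of $\tilde V^\infty_k(t)e^{-2imt}$ satisfy*
$$R=-ig\mathsf c/2\ \text{ on }S_1,\qquad R=0\ \text{ on }S\setminus S_1,\tag{4.1}$$
$$\sum_{(k,m)\notin S}|R(k,m)|\lesssim\rho^9,\qquad\sum|R(k,m)|(|k|+|m|)^{1/10}\lesssim1,\tag{4.2}$$
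$$\sum_k\sup_{m,t}\Big|\frac1\tau\int_t^{t+\tau}\tilde V_k^\infty(t')e^{-2imt'}dt'-R(k,m)\Big|\lesssim\tau^{-1/10}\qquad(\tau\ge1).\tag{4.3}$$

*Proof.* For each word, choose $I_a$ and $I_c$ in an interval of length $\rho^3$ about $(|m|/\sqrt2)^{2/3}\rho^2$. For each damper, choose $I_p\in(A^\infty/g)^2+[0,p^{-4}]$. Take these *free* actions to be independent and uniformly distributed.

By (B3), the equations $\chi_a-\chi_b+\chi_c=0$ determine $I_b=I_a+I_c+O(\rho^4)$. The map from the free actions to the corresponding $\chi_p$ has derivative $-\mathrm{Id}+O(\rho^2)$ on $\ell^2$.

Expand $\Psi(\sqrt Ie^{i\varphi})=\sum_\ell c_\ell e^{i\ell\cdot\varphi}e^{ik(\ell)x}$. By (B1), $\sum\ell_p=1$ and $k(\ell)=\sum p\ell_p$. Cauchy's estimates, with a fixed radius at the letters and radii $c|p|^{-1/2}$ at the dampers, give
$$|c_\ell|\lesssim\prod_{\rm letters}(C\rho)^{|\ell_p|}\prod_{\rm dampers}|p|^{-|\ell_p|/2}.\tag{4.4}$$
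Let $p(\ell)=\max\{\langle p\rangle:\ell_p\ne0\}$. The dampers form finitely many lacunary sequences. So the right side of (4.4) remains summable after multiplication by $|\ell|_1p(\ell)^{2/5}$.

Call $\ell$ *resonant* if it is an integer combination of the vectors $\mathbf e_a-\mathbf e_b+\mathbf e_c$ of the words. Then $\ell\cdot\chi=0$. Otherwise $\ell\cdot\chi=\ell'\cdot\chi$ for a nonzero integer vector $\ell'$ on the free indices. The derivative of this function in the direction $\ell'/|\ell'|_2$ has modulus at least $1/2$. Slicing in that direction gives
$$\mathbb P\big(\operatorname{dist}(\ell\cdot\chi,\tfrac15\mathbb Z)<x\big)\lesssim x|\ell|_1^2p(\ell)^4.$$
Therefore $\sum|c_\ell|\operatorname{dist}(\ell\cdot\chi,\frac15\mathbb Z)^{-1/10}$, summed over nonresonant $\ell$, has bounded expectation. Fix actions for which it is bounded. This proves (4.3) for all choices of phases, and only resonant $\ell$ contribute to $R$.

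A resonant $\ell$ with $\sum\ell_p=1$ is either a single word or has $|\ell|_1\ge9$. For a word, $a-b+c=k$ and $a^2-b^2+c^2=k^2-2m$. This proves (4.2).

Comparing the coefficients of a word in (2.1) gives $-2mc_\ell=2\sqrt{I_aI_bI_c}+O(\rho^4)$. Thus, on $S$,
$$R(k,m)/g=e^{i\psi_1}+e^{i\psi_2}+e^{i\psi_3}+O(\rho),$$
where the phases $\psi_i$ of the words can be chosen independently. The error is small in $C^1$ as a function of the phases. Put $\psi_3=0$. The map $(\psi_1,\psi_2)\mapsto e^{i\psi_1}+e^{i\psi_2}$ is a local diffeomorphism over $\{0<|z|<2\}$. The implicit function theorem gives (4.1). ∎

## 5. The model dynamics

Let $B(z)$ be the vector field obtained by summing
$$\dot z_3=\mathsf cz_1z_2,\qquad\dot z_1=-\mathsf c\bar z_2z_3,\qquad\dot z_2=-\mathsf c\bar z_1z_3$$
over the designed triads. By (2.2) and (4.1), this is the averaged equation for $z_\alpha=g\tilde u_{n_\alpha}$.

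Call $z$ *symmetric* if the amplitudes at the node $(j,r)$ and its attached modes equal those for $(j,0)$ when $r$ is even, and their conjugates when $r$ is odd. This class is invariant. Write $X_j$ for the amplitude of the node $(j,0)$, and put $X_{j_0-1}=0$. Then
$$\dot X_j=|X_{j-1}|^2-2X_j\operatorname{Re}X_{j+1}+\varepsilon\sum_\nu p_\nu q_\nu.\tag{5.1}$$
A helper $p$ with partner $p^*$ and damper $A$ satisfies
$$\dot p=-\varepsilon\bar qX_j-\varepsilon A\overline{p^*},\qquad\dot p^*=-\varepsilon A\bar p,\qquad\dot A=\varepsilon pp^*,\tag{5.2}$$
and likewise for $q$. Level $j$ will be erased between the times
$$t_j^\pm=(\tfrac12\log2\pm\varepsilon_0)/\mu_j.$$

**Lemma 5.** *Suppose that $\dot Z_j=|Z_{j-1}|^2-2Z_j\operatorname{Re}Z_{j+1}+f_j$ on $[t_0,t_j^-]$ for $j\ge j_0$, and set $Z_j=0$ afterwards. Let $Z_{j_0+1}(t_0)=N_{j_0+1}^{-1}$, with the other initial values zero. Assume $\int|f_j|\le\varepsilon_1\mu_j$, where $\varepsilon_1$ is smaller than an absolute constant. Then, with $C_0$ absolute,*
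$$\sum N_j^2|Z_j|^2=1+o(1),\qquad\operatorname{dist}(Z_j,\mathbb R_+)\le2\varepsilon_1\mu_j,\qquad|Z_j|\le C_0/t.$$

*Proof.* The quadratic terms define a smooth vector field in the norm $(\sum N_j^2|Z_j|^2)^{1/2}$, and they conserve this norm. The forcing changes it by $o(1)$. So the solution exists and $|Z_j|\le2/N_j$.

The distance $d_j=\operatorname{dist}(Z_j,\mathbb R_+)$ satisfies $\dot d_j\le2d_{j+1}d_j+|f_j|$. On any bounded time interval, the second claim is immediate for large $j$. It follows for all $j$ by downward induction, because $\mu_jt_j^-\le1$.

Put $H_k=\sum_{i\le k}2^{i-k}|Z_i|^2$. Apart from forcing and downward jumps,
$$\dot H_k=-4|Z_k|^2\operatorname{Re}Z_{k+1}.$$
Suppose that $\sup_kH_k(t)\le a^2$ with $a\ge1/t$. We claim that $\sup_kH_k(t+C_1/a)\le a^2/4$ for an absolute $C_1$.

Every surviving level has $\mu_k\le a$. Hence the total increase of each $H_k$ on this interval is $O(C_1\varepsilon_1a^2)$. Suppose that $|Z_k|\ge a/8$ at some time. During the next $c/a$ units of time, either level $k$ is set to zero or $|Z_k|\ge a/10$. In the second case the equation for $Z_{k+1}$ forces $\operatorname{Re}Z_{k+1}\ge c'a$ on the second half of that period, so $H_k$ drops by $c''a^2$.

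It follows that the set where $|Z_k|\ge a/8$ has measure at most $C/a$, where $C$ is independent of $C_1$ when $C_1\varepsilon_1$ is small. Take $C_1>7C$. For each $j$ there is then a time at which $|Z_k|<a/8$ for $j-5\le k\le j$. At that time $H_j\le a^2/32+2^{-6}H_{j-6}\le a^2/8$. This proves the claim.

Iterating from $a=1/t_0$ gives $|Z_j|\le C_0/t$. The total energy removed at the times $t_j^-$ is then $O(\sum N_j^2\mu_j^2)=o(1)$. ∎

### Norms

Put $\Lambda=t^{1+\delta}$ and $\sigma(\eta)=\rho^4P(\eta)^{-1-\kappa}$. Note that $\sigma(\eta+\eta')\le\max(\sigma(\eta),\sigma(\eta'))$. Define
$$w(t,n)=t^\gamma e^{\sigma(\eta)t}(\Lambda+|n|)^s,\qquad d(t,n)=\gamma/t+\sigma(\eta)\le\partial_tw/w,$$
$$\|f\|_Y=\|d^{1/2}wf\|_{L^2_t\ell^2},\qquad\|f\|_X=\|wf\|_{L^\infty_t\ell^2}+\|f\|_Y.$$
We use the same norms for vectors indexed by network modes, and write $\sigma_\alpha=\sigma(\eta_\alpha)$.

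### The fixed point set

Fix $T>t_0$. Let $\mathcal K$ consist of the triples $(X,\omega,e^\circ)$ with the following properties. The controls $\omega_j\in\mathbb C$ satisfy $|\omega_j|\le4C_0$. The Lipschitz functions $X_j$ on $[t_0,\infty)$ satisfy
$$|X_j|\le\min(2C_0/t,\ 2/N_j,\ 20tN_j^{-2}+\mu_j),\qquad|\dot X_j|\le N_j^{-3/2}e^{-\mu_jt/4},\tag{5.3}$$
$$\operatorname{dist}(X_j,\mathbb R_+)\le\sqrt{\varepsilon_0}\,\mu_j,\quad|X_{j_0}|\le\sqrt{\varepsilon_0}\,\mu_{j_0},\quad|X_j|\le\varepsilon_0\mu_je^{-\mu_jt/4}\ \text{ for }t\ge t_j^+.\tag{5.4}$$
The vector $e^\circ$ is indexed by the transverse network modes. Its components are $1$-Lipschitz and vanish for $t\ge T$, and $\|e^\circ\|_X\le g$. The set $\mathcal K$ is convex, and it is compact for componentwise locally uniform convergence.

We now associate network amplitudes to a point of $\mathcal K$.

**Helpers.** Choose $h(\tau)=\sum_{\nu\le M}h_\nu e^{-2\nu\tau}\ge0$ with $\int_0^\infty h=1$ and with $h\le\varepsilon_0^2e^{-\tau}$ for $|\tau-\frac12\log2|\ge\varepsilon_0$. A normalized high power of $e^{-2\tau}-e^{-4\tau}$ has these properties. This fixes $M$.

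In (5.2) put $\tau=\mu_jt$, $X_j=\mu_j\mathsf x$, $A=\mu_j\mathsf A/\varepsilon$ and $(p,p^*,q)=\mu_j\varepsilon^{-1/2}(\mathsf p,\mathsf p^*,\mathsf q)$. Then
$$\mathsf p'=-\mathsf A\overline{\mathsf p^*}-\varepsilon\bar{\mathsf q}\mathsf x,\qquad(\mathsf p^*)'=-\mathsf A\bar{\mathsf p},\qquad\mathsf A'=\varepsilon\mathsf p\mathsf p^*,\qquad|\mathsf x|\lesssim\frac{e^{-\tau/4}}{\tau+N_j^{-\kappa}}.$$
For $\varepsilon=0$, take both dampers equal to $\nu$, and take $\mathsf p=\overline{\mathsf p^*}=-\omega_jh_\nu e^{-\nu\tau}$ and $\mathsf q=\mathsf q^*=e^{-\nu\tau}$.

For small $\varepsilon$, keep the values of $\mathsf p+\overline{\mathsf p^*}$ and $\mathsf q+\overline{\mathsf q^*}$ at $\tau=1$, and integrate the other coordinates from infinity. The integral equations are a contraction for the weight $(\tau+N_j^{-\kappa})^{-1/10}e^{-\tau/2}$. The correction is $O(\varepsilon)$ times this weight. In particular,
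$$\varepsilon\sum_\nu p_\nu q_\nu=-\mu_j^2\omega_jh(\tau)+O(\varepsilon\mu_j^2\tau^{-1/5}e^{-\tau}).\tag{5.5}$$
Let $z^0$ be the symmetric vector formed by $X$ and these solutions.

**Stable directions.** Two linear terms are unstable backward in time. We will move them from the error equation into the model.

Let $\mathcal L$ act on each helper and its partner by $(y_p,y_{p^*})\mapsto-\nu\mu_j(\bar y_{p^*},\bar y_p)$. Let $\Pi$ be the real orthogonal projection of $\mathbb C^4$ onto $\Sigma=\{(x,\bar x,x,\bar x)\}$. Define $\mathcal P$ to be $\mathcal L$ on helpers and partners, and
$$\mathcal P=-2\operatorname{Re}X_{j+1}\,\mathbf 1_{t\le t_{j+1}^+}\,\Pi\quad\text{on the nodes of level }j.$$

On helpers and partners, solve $\dot y=\mathcal L(y+e^\circ)$. We require $y_p+\bar y_{p^*}=0$ at $t=1/\mu_j$ and $y_p-\bar y_{p^*}=0$ at infinity. Put $y=0$ on the other modes.

Conjugated by $d^{1/2}w$, the Green kernel is $O(\mu_je^{-\mu_j|t-t'|/2}(1+t'/t)^{1/2-\gamma})$. Young's inequality for $t\ge1/\mu_j$ and a Hilbert–Schmidt bound for $t\le1/\mu_j$ give $\|y\|_Y\lesssim g$. Direct integration also gives $\|y\|_X\lesssim1$ and $|y_\alpha|\lesssim\mu_\alpha$.

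Put $z=z^0+y$. For transverse $\alpha$ the preceding bounds give
$$|z_\alpha^0|\lesssim\frac{e^{-\mu_\alpha t/8}}{t+N_\alpha},\qquad e^{\sigma_\alpha t}|y_\alpha|\lesssim(\Lambda+N_\alpha)^{-s},\qquad e^{\sigma_\alpha t}|\dot z_\alpha|\lesssim\frac{N_\alpha^{-1/3}}t,\tag{5.6}$$
$$\|z_\alpha\|_X+N_\alpha^{1/2}\|\dot z_\alpha\|_X\lesssim N_\alpha^{1.2\delta}.\tag{5.7}$$
The first constant in (5.6) is independent of $\rho$. For (5.7) we used $(1+\kappa)(\gamma+s(1+\delta))-1<1.2\delta$. Dampers satisfy $|z_\alpha|\lesssim N_\alpha^{-1-0.9\kappa}$ and $\sum|A-A^\infty|\lesssim1/t$. Summing over all network modes,
$$\sum_{N_\alpha>\Lambda}N_\alpha^s|z_\alpha|\lesssim\Lambda^{-\kappa/3}.\tag{5.8}$$

**Updating $X$ and $\omega$.** We want (5.1) to hold with the extra forcing $(\mathcal Pe^\circ)_{j,0}$. Write this equation as
$$\dot X_j=|X_{j-1}|^2-2X_j\operatorname{Re}X_{j+1}-\mu_j^2\omega_jh(\mu_jt)\mathbf 1_{[t_j^-,t_j^+]}+f_j,\tag{5.9}$$
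where $f_j$ is computed from the given point of $\mathcal K$. The extra forcing is $O(|X_{j+1}|/(\Lambda+N_j))$ and vanishes after $t_{j+1}^+$, so its integral is $o(\mu_j)$. By (5.5),
$$\int|f_j|\lesssim\varepsilon_0^2\mu_j,\qquad|f_j|\lesssim\varepsilon_0^2\mu_j^2e^{-\mu_jt}\quad(t\ge t_j^+).$$
Define $(X',\omega')$ in three pieces.

1. On $[t_0,t_j^-]$, let $X_j'=Z_j$ be given by Lemma 5, with forcing $f_j+|X_{j-1}|^2\mathbf 1_{t>t_{j-1}^-}$. The integral of this forcing is $O(\varepsilon_0\mu_j)$.
2. On $[t_j^+,\infty)$, solve $\dot X_j'=|X_{j-1}|^2-2X_j'\operatorname{Re}X_{j+1}+f_j$ with $X_j'(\infty)=0$. Since $\int_{t_j^+}^\infty|X_{j+1}|\lesssim1$, we get $|X_j'|\lesssim\varepsilon_0^2\mu_je^{-\mu_jt/2}$.
3. On $[t_j^-,t_j^+]$, integrate (5.9) with the old quadratic terms. Replace $\omega_j$ by the unique $\omega_j'$ that joins the two pieces.

In the third piece $X_j'$ stays within $O(\varepsilon_0\mu_j)$ of the segment from $Z_j(t_j^-)$ to $0$, because $h\ge0$. Also $\omega_j'=Z_j(t_j^-)/\mu_j+O(\varepsilon_0)$. In the first piece $|\dot Z_j|$ is at most $14N_j^{-2}$ plus the forcing, and $Z_{j_0}=O(\varepsilon_0\mu_{j_0})$ because this level starts at zero and has no level below it. Hence $(X',\omega')$ satisfies all the conditions defining $\mathcal K$.

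## 6. The error equation

Fix a point of $\mathcal K$. Let $b(t)$ equal $b^\infty+(A-A^\infty)/g$ at the dampers and $b^\infty$ elsewhere. The unknowns are phases $\varphi_p(t)$ and an error $e=e_0+r$, with $e_0$ axial and $r$ transverse. Put
$$\zeta=e^{-i\varphi}b+e_0,\qquad\dot\varphi_p=p^2+\chi_p(|\zeta|^2),\qquad V=\Psi(\zeta),\qquad U=V-e_0.$$
For a damper $p$ and for the partner in its triad, set $\vartheta_\alpha=\varphi_p-p^2t$. For the other modes set $\vartheta_\alpha=0$. These phases cancel in every designed triad. For a network vector $f$ write $[f]=g^{-1}\sum e^{-i\vartheta_\alpha}f_\alpha E_{n_\alpha}$.

Let $D$ and $W^0$ be the axial and transverse parts of $[z]=\sum a_\alpha E_{n_\alpha}$. By (B2), $U-D$ is bounded in $H^2$ while $e_0$ is small in $H^1$. Using Lemma 1, define
$$W=\sum_{\alpha\text{ transverse}}\mathcal D_{n_\alpha}a_\alpha,\qquad u=U+W+e.$$
Let $G$ be the axial part of $\mathcal N(u)-\mathcal N(V)$. By (B1), $u$ solves (2.1) if
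$$(i\partial_t+\Delta)e=\mathcal N(u)-\mathcal N(V)-(i\partial_t+\Delta)W+\chi e_0+\mathcal S(V)G-ie^{-i\varphi}\dot b.\tag{6.1}$$

We modify (6.1) by replacing $\dot z$, inside $\partial_tW$, with
$$B(z^0)+\mathcal Ly+\mathcal Pe^\sharp,\qquad e_\alpha^\sharp=ge^{i\vartheta_\alpha}\tilde e_{n_\alpha}.\tag{6.2}$$
At a fixed point this replacement will be exact. We impose $e(T)=0$ and $\varphi_p(T)=(p^2+\chi_p(I^\infty))T$, where $I^\infty=|b^\infty|^2$.

The axial equation gives
$$Q=\mathcal N(V)-\chi e_0-\mathcal S(V)G+ie^{-i\varphi}\dot b.$$
By the formulas in Lemma 1, the modified system is semilinear and locally Lipschitz in $(e,\varphi-p^2t)\in H^s\times\ell^\infty$.

**Proposition 6.** *The solution exists on $[t_0,T]$ and satisfies $\|e\|_X\le1$ and $\|\partial_t\tilde e\|_X\lesssim1$.*

*Proof.* Assume that $\|e\|_X\le1$ on $[t_*,T]$. All norms and integrals below are taken within this interval. We have
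$$\tfrac12\|we(t)\|_2^2+\int_t^T\|d^{1/2}we\|_2^2\le-\operatorname{Re}\int_t^T\langle\partial_t\tilde e,w^2\tilde e\rangle.\tag{6.3}$$
It suffices to bound the right side from above by a sufficiently small absolute constant.

A term $F$ in (6.1) contributes at most $\|wF\|_{L^1L^2}$, and at most $\|d^{-1}F\|_Y$. We say that a term linear in $e$ has *rate* $\lambda$ if it contributes $O(\int\|\lambda^{1/2}we\|_2^2)$. Rates that are small multiples of $d$ are acceptable.

By Lemma 1, the right side of the modified equation is the sum of $\mathcal S(V)G$ and the terms
$$F_1=2(|U|^2-\|U\|_2^2)r+\chi e_0+2\mathcal N(U,W^0,e)+2\mathcal N(W^0,U,e),$$
$$F_2=U^2\bar r+2\mathcal N(U,e,W^0)-i[\mathcal Pe^\sharp],$$
$$F_3=\mathcal N(W^0,U,W^0)+2\mathcal N(U,W^0,W^0)+\sum_{\alpha\text{ transverse}}2UD_{>|n_\alpha|/4}\overline{a_\alpha E_{n_\alpha}}-i[B(z)],$$
and a remainder $F_4$. The remainder consists of:

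* (i) the term $i[B(z)-B(z^0)-\mathcal Ly]$;
* (ii) the errors $f_3,f_4$ of Lemma 1, the factors $f_1,f_2$ multiplying (6.2), and the terms containing $\dot\vartheta_\alpha$;
* (iii) terms $UWW$ and $UWe$ with a factor $W-W^0$;
* (iv) terms $WWW$ and $WWe$;
* (v) terms with at least two factors $e$.

By (5.6) and (5.8),
$$\sum_ne^{\sigma(\eta)t}(1+|n|/\Lambda)^s|W_n|\lesssim\frac{\log t}t.\tag{6.4}$$
We also have $\sum\langle k\rangle^s|U_k|\lesssim\rho$, $\|e\|_2\le\Lambda^{-s}$ and $\sum e^{\sigma(\eta)t}|e_n|\lesssim1$. Hence $\|Q\|_{H^1}\lesssim1$, $\|Q-\mathcal N(U)\|_2\lesssim1/t$, and $\|\partial_t\tilde e\|_2\lesssim t^{-1}\log t$.

**Step 1: the axial phases.** Let $J\subset[t,t+1]$ be an interval, and let $\phi$ be axial and bounded in $L^\infty_tH^1\cap C_t^{1/2}L^2$. We claim that
$$\Big|\int_J\langle G,\phi\rangle\Big|\lesssim t^{-2-2\delta}.\tag{6.5}$$

Consider the terms of $G$ with one factor $U$, one factor $a_\alpha E_{n_\alpha}$ with $N_\alpha\ge t^{1/2}$, and one factor $W^0$ or $r$. All other terms are $O(t^{-2-2\delta})$ in $L^1_x$. Here we use that transverse modes with $N_\alpha<t^{1/2}$ are smaller than every power of $t$.

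The selected terms are $O(t^{-2}\log^2t)$ in $L^2$. We may therefore restrict the frequencies of $U$ and $\phi$ to at most $t^{1/10}$. The other transverse frequency is then $\pm n_\alpha+O(t^{1/10})$, with an axial displacement. Every nontrivial triad of this form has $|m|\gtrsim t^{1/2}$. Integration by parts bounds the time integral of these terms, over any subinterval, by $t^{-7/3}$ in $L^2$. Freezing $\phi$ on subintervals of length $t^{-1/6}$ proves (6.5).

Apply (6.5) to the symplectic gradients of $\sum c_pI_p$, with $|c_p|\le1$. They have the required regularity by (B1) and (2.3), since $V\in L^\infty H^1\cap C^{1/2}L^2$. The terminal condition gives $\|I(T)-I^\infty\|_1\lesssim T^{-3/2}$. Hence $\|I(t)-I^\infty\|_1\lesssim t^{-1-2\delta}$. By (B3), Lemma 2 and integration of the phases,
$$|\chi_n(I(t))|\lesssim\langle n\rangle^{-3/2}+t^{-1-2\delta},\qquad\|U-V^\infty\|_2\lesssim t^{-2\delta},\qquad\sum_k|U_k-V_k^\infty|\lesssim t^{-\delta}.\tag{6.6}$$
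The last bound follows by interpolation with $H^1$.

**Step 2: time derivatives and (v).** Equations (5.7), (6.4) and (6.6) now give $\|w\partial_t\tilde e\|_2\lesssim1$.

We use Bourgain's bilinear estimate [1]. A product of two free waves, with or without conjugation, is bounded in $L^2_{t,x}$ with an arbitrarily small loss of derivatives on the lower frequency. Over a full time period, this norm does not decrease when the Fourier coefficients are replaced by majorants. We may therefore use
$$w(n_1\pm n_2)\lesssim w(n_1)e^{\sigma(\eta_2)t}\qquad(|n_2|\le|n_1|).$$
On a unit interval $J$, the bound on $\partial_t\tilde e$ lets us expand $e$ in an absolutely summable series of time-modulated free waves. Thus (v) satisfies
$$\|wF\|_{L^2(J;L^2)}\lesssim\Lambda^{\kappa-s}\le t^{-1-\delta/2}.$$
Its contribution to (6.3) is $o(1)$.

All other terms with at least two factors from $W,e$ are $O(t^{-1+2\delta})$ in the weighted norm. By (2.3), $\mathcal S(V)G$ obeys the same bounds as $G$. Apart from the potential term, $U^2\bar r$ and $\chi e_0$, the remaining terms are indexed by transverse modes $\alpha$. They lie in the rows $\eta=\pm\eta_\alpha$ and have $X$ norm $O(N_\alpha^{-1+2\delta})$. The part $t^{-1-2\delta}$ of $\dot\vartheta_\alpha$ is included in the first group. It follows that $\|\partial_t\tilde e\|_X\lesssim1$.

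**Step 3: averaging.** For a size $N$ put $K=N^{1/10}$ and $\tau=K^{1/2}$. Let $\Xi=\{|\xi|>K,\ P(\eta)>K\}$. On times $t\ge N^{1/2}$ we claim
$$\big\|\mathbf 1_\Xi\big(\tilde e(\cdot+h)-\tilde e\big)\big\|_Y\lesssim K^{-1/4}\qquad(0\le h\le\tau).\tag{6.7}$$

In the potential term and in $U^2\bar r$, the frequencies of $U$ above $K/4$ have total size $O(K^{-1})$. For the remaining frequencies $k,k'$, the phases are $2(k-k')(\xi-k)$ and $2(n-k)\cdot(n-k')$. Both are $\gtrsim K$ in modulus, so integration by parts gains $K^{-1}$. By Step 2 and (6.6), all other terms of $\mathbf 1_\Xi\partial_t\tilde e$ are $O(K^{-3/4})$ in $Y$. The weights on $\Xi$ change by a factor $1+O(\tau/K)$ over time $\tau$. Integrating over time $h$ proves (6.7).

Now consider a term of (6.3) with $|k|\le K$, on times when $N\le\Lambda$, in which every frequency of $e$ belongs to $\Xi$. We may replace its coefficient $\tilde U_ke^{-2imt}$ by its average over $[t,t+\tau]$. Indeed, Fubini's theorem moves the averaging to the other factors, whose variation is controlled by (5.6), (5.7), (6.6) and (6.7). The two end intervals have length $\tau$. On them we use the supremum part of the $X$ norm and an amplitude $O(N^{-1})$.

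By (4.3) and (6.6), we can thus replace $\tilde U_ke^{-2imt}$ by $R(k,m)$. The cost, measured as the size of a coefficient, is
$$O(N^{-1.9\delta})\ \text{ for each }k,\qquad O(N^{-\delta/2})\ \text{ after summing over }|k|\le K.\tag{6.8}$$
These bounds are uniform in $m$.

**Step 4: $F_1$ and $\mathcal S(V)G$.** The operator $e\mapsto F_1$ is Hermitian, so only its commutator with $w$ contributes. For the potential this has rate $1/\Lambda$.

The factor $U_ka_\alpha$ couples frequencies whose weights have ratio at most $e^{\sigma_\alpha t}(1+C(N_\alpha+|k|)/\Lambda)^s$. By (5.6) and (5.8), these terms have rate
$$\frac\rho g\sum_\alpha\frac{e^{-\mu_\alpha t/8}(e^{\sigma_\alpha t}-1)}t+O\Big(\frac{\log t}\Lambda\Big)\lesssim\frac{\rho^2+o(1)}t.$$

For $\mathcal S(V)G$, split $e_0$ at frequency $\Lambda$ on each unit interval. For the low part, apply (6.5) to $(t^\gamma\Lambda^s)^{-1}\mathcal S(V)^*(w^2e_0)$. This function has the required regularity by (2.3) and Step 2. For the high part, (2.3) bounds the integrand by $t^\gamma\|G\|_{H^{s-1}}\lesssim\Lambda^{-1}\|wG\|_2\lesssim\Lambda^{-1}$. Both contributions are $o(1)$.

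**Step 5: $F_3$ and $F_4$.** Each product in $F_3$ contains two network modes. Let $\alpha$ be a transverse one of least size $N$, and let $\alpha'$ be the other, of size $N'\gtrsim N$. We distinguish three cases.

* If one size exceeds $\Lambda$, then (5.8) and (6.4) bound the sum of these terms by $\|wF\|_2\lesssim t^{\gamma-1}\Lambda^{-\kappa/3}\log t$. Its integral is $o(1)$.
* If $N^{1.1}<N'\le\Lambda$, the output has $\sigma=\sigma_\alpha$. By (5.7) the contribution is $O(N^{1+\kappa+1.2\delta}/N')$. These sum to $o(1)$.
* Otherwise, a coefficient of size $\lambda$ contributes $O(\lambda N^{1.3\delta})$. This follows from (5.7), using $e^{\sigma_{\alpha'}t}|z_{\alpha'}|\lesssim1/t$ for transverse $\alpha'$, and $|z_{\alpha'}|\lesssim N^\kappa\sigma_\alpha$ for a damper. There are $O(\log N)$ choices of $\alpha'$.

In the last case, frequencies $|k|>K$ give $\lambda\lesssim K^{-1}$. For the others we apply Lemma 3(b). If $|m|\gtrsim N$, integration by parts gives $\lambda\lesssim N^{-1}$. The remaining labels lie in the finite set $S$, and their outputs lie in $\Xi$. By (6.8) we may replace their coefficients by $R$, at the cost $\lambda\lesssim N^{-1.9\delta}$. By (4.1) and Lemma 3(b), the resulting terms cancel $-i[B(z)]$ exactly. Thus $F_3$ contributes $o(1)$.

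The same three cases handle the terms $UWW$ in (iii), with $\lambda\lesssim N^{-1}$. The terms $UWe$ in (iii) have rate $o(1)/t$. The terms (iv) are $O(t^{-2+2\delta})$ in the weighted norm.

For (ii), use (5.8) when $N_\alpha>\Lambda$. When $N_\alpha\le\Lambda$, Lemma 1 and (6.6) bound these terms by $N_\alpha^{-3/2}+t^{-1-2\delta}$ times a quantity of $X$ norm $O(N_\alpha^{1.2\delta})$. The first factor is $O(N_\alpha^{-1.9\delta}d)$. So the total contribution is $o(1)$.

In (i), the coefficients of $y$ are $\varepsilon X_j$, $\varepsilon(A-A^\infty)$, and $\varepsilon$ times helper or partner amplitudes. They are all $O(\sqrt\varepsilon\,t^{-1}e^{-\mu_jt/8})$. Since $\|y\|_Y\lesssim g$, they contribute $O(\sqrt\varepsilon)$. The terms quadratic in $y$ contribute $o(1)$ by (5.6).

**Step 6: $F_2$.** In the rows $\pm\eta$, split
$$U^2=U_{\le|\eta|/2}^2+2UD_{>|\eta|/2}+\text{remainder}.$$
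The remainder has rate $|\eta|^{-3/2}+\Lambda^{-1}$. The first term has phases at least $\eta^2$, so integration by parts gives rate $\eta^{-2}$ and boundary terms $o(1)$. Both rates are $o(d)$.

Apart from $\mathcal P$, what remains is a sum over triads $n_1+n_2=n_\alpha+k$, with both $n_1$ and $n_2$ carried by $e$. The mode $\alpha$ is transverse, or is a damper with $|n_\alpha|>|\eta_1|/2>0$. Put $N=N_\alpha$.

Modes with $N>\Lambda$ have total rate $1/\Lambda$, as does the corresponding part of $\mathcal P$. Let $N\le\Lambda$. By (5.6), a coefficient of size $\lambda$ gives rate $O(\lambda d)$, with the ratio of the weights included. For a damper we use $|A|\lesssim\mu_\alpha+1/t$. Hence any gain of a power of $N$ is acceptable after summing over $\alpha$. We remove three kinds of terms.

* If $|k|>K$, we gain $K^{-1}$.
* If some $P(\eta_i)<N^{3/4}$, then $P(\eta_1)=P(\eta_2)$. The rate is $N^{-1}\lesssim N^{-1/5}\sigma(\eta_1)$.
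* In the remaining range, suppose that $|\xi_1|\le K$; the case $|\xi_2|\le K$ is the same. We have $m=\eta_1\eta_2+(\xi_1-k)(\xi_\alpha-\xi_1)$. If $\eta_1\eta_2\ne0$, then $|m|\gtrsim N^{3/2}$. If $\eta_1=0$, then $\xi_1\ne k$ because the triad is nontrivial. If $\eta_2=0$, then $\eta_1=\eta_\alpha\notin\mathbb Z$, and so $\xi_1\notin\mathbb Z$. In every case $|m|\gtrsim N$, and we integrate by parts.

For the remaining terms, (6.8) replaces the coefficient by $R(k,m)$. By (4.2) we may also assume $|k|+|m|\le K^{1/2}$.

Consider first labels outside $S$. Fix a label, a transverse type, and $n_1$. The equation $(n_1-k)\cdot(v+o-n_1)=m$ holds for at most one position $v$ of that type. Otherwise $(n_1-k)\cdot(o-n_1)=m$, which contradicts $|\xi_1|>K$. Schur's test and (4.2) then give rate $\rho^9/(gt)=\rho^6/t$. For the dampers, direct summation gives rate
$$\rho^6(|\eta|^{-1-\kappa}+1/t)\lesssim\rho^2d.$$

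Labels in $S\setminus S_1$ contribute nothing. For labels in $S_1$, Lemma 3(a) leaves only the following triads.

* Feeding triads have rate $\varepsilon/t$.
* Damping triads cancel the part $\mathcal L$ of $\mathcal P$, up to rate $\varepsilon|A-A^\infty|\lesssim\varepsilon/t$.
* Chain triads into level $j_0$, and chain triads into level $j+1$ after time $t_{j+1}^+$, have rate $\sqrt{\varepsilon_0}/t$ by (5.4).

There remain the chain triads into level $j+1$ for $t\le t_{j+1}^+$. Up to rate $(\sqrt{\varepsilon_0}+\rho^4+o(1))/t$, we may replace $X_{j+1}$ by a number $x\ge0$ and take the weights of the four nodes of level $j$ to be equal. These triads then contribute
$$-x\big(\overline{\tilde e_{j,r+1}}+\overline{\tilde e_{j,r-1}}\big)$$
to $\partial_t\tilde e_{j,r}$. This real symmetric operator equals $-2x$ on $\Sigma$, equals $2x$ on $i\Sigma$, and vanishes on their orthogonal complement. After subtracting $\mathcal P=-2x\Pi$ it is nonnegative. Its contribution to the right side of (6.3) is therefore nonpositive.

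Altogether, the right side of (6.3) is at most
$$O(\sqrt{\varepsilon_0})+O(\sqrt\varepsilon)+O(\rho^2)+o(1).$$
Choosing the parameters in the stated order gives $\|e\|_X\le1/2$. Continuation proves the proposition. ∎

## 7. Proof of the theorem

By Section 5 and Proposition 6, the map
$$(X,\omega,e^\circ)\longmapsto(X',\omega',e^\sharp)$$
sends $\mathcal K$ to itself. It is continuous. Indeed, on $[t_0,T]$ the given amplitudes and forcing terms have uniformly summable tails with weight $N_\alpha^s$. Componentwise convergence therefore gives convergence of the coefficients of the locally Lipschitz systems we have solved. The integrals to infinity converge by domination.

The Schauder–Tychonoff theorem gives a fixed point. There (5.9) holds, so (6.2) equals $\dot z$. Thus $u_T=U+W+e$ solves (2.1) on $[t_0,T]$.

The function $u_T$ is the sum of its undressed node waves and a function bounded in $H^s$, uniformly in $t$ and $T$. By (5.3),
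$$\|u_T(t)\|_{H^s}^2\lesssim1+\sum_jN_j^{2s}\min(t^{-1},\,tN_j^{-2}+\mu_j)^2\lesssim t^{2(s-1)}.$$
Lemma 5 gives $\sum N_j^2|X_j|^2\ge1/2$, while $\sum_{N_j\le ct}N_j^2|X_j|^2\lesssim c^2$. Hence there are $c>0$ and $t_1$, independent of $T$, such that
$$\|\mathbf 1_{|n|\ge ct}\,u_T(t)\|_{H^1}\ge c\qquad(t_1\le t\le T).$$

Let $T\to\infty$ along a sequence for which $u_T(t_0)$ converges weakly in $H^s$ and strongly in $H^1$. The flow is continuous on $H^1$ [1], so the limit solution satisfies both estimates for all $t\ge t_1$.

The second estimate gives the lower bound in the theorem for every exponent in $(1,s_0]$. The first gives the upper bound, by interpolation with the conserved energy. Undoing the phase rotation and the scaling, and translating time, completes the proof. ∎
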